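\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{assumptionH}{Assumption H}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title[Poincar\'e inequalities and cutoff for Glauber--Kawasaki dynamics]{Poincar\'e inequalities and cutoff for non-attractive Glauber--Kawasaki dynamics via gradient estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spin flip dynamics with fast stirring on the discrete torus of side $N$ in dimension $d$. The flip rates are local and positive, but need not be attractive or reversible. We assume only that the reaction term of the hydrodynamic equation has a single zero, with slope $-\kappa<0$ there. We prove that the non-equilibrium steady state satisfies a Poincar\'e inequality whose constant depends neither on the volume nor on the stirring rate, that the spectral gap converges to $\kappa$, and that the process has cutoff at time $(1+o(1))\frac{d}{2\kappa}\log N$ with a bounded window. Cutoff throughout this regime was known for attractive rates in dimensions one and two. The main step is a pointwise $\ell^2$ gradient estimate for the semigroup, for which our assumption is also necessary.
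\end{abstract}

\maketitle

\section{Introduction}

Let $\T=(\Z/N\Z)^d$ and $n=N^d$. This paper concerns the Markov process $(X_t)_{t\ge0}$ on $\Omega=\{0,1\}^{\T}$ with generator
\begin{equation}\label{generator}
Lf(\eta)=\lambda\sum_{x\sim y}\big(f(\eta^{xy})-f(\eta)\big)+\sum_{x\in\T}c_x(\eta)\big(f(\eta^x)-f(\eta)\big).
\end{equation}
The first sum runs over unordered pairs of nearest neighbours. The configuration $\eta^{xy}$ is obtained from $\eta$ by exchanging the values at $x$ and $y$, and $\eta^x$ by flipping the value at $x$. The number $\lambda\ge1$ is the stirring rate. The flip rates are $c_x(\eta)=c(\eta_{x+\cdot})$, where $c$ is a fixed function of the coordinates in $B=\{-r,\dots,r\}^d$, $r\ge1$, with
\[
0<a\le c\le b .
\]
We always take $N>4r+2$. We write $P_t=e^{tL}$ and denote by $\mu$ the unique invariant probability measure. In general $\mu$ is not reversible and no formula for it is known.

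This process is called the Glauber--Kawasaki, Glauber--Exclusion or reaction--diffusion model. It was introduced by De Masi, Ferrari and Lebowitz \cite{dfl}. Put
\[
R_x(\eta):=(1-2\eta_x)c_x(\eta),\qquad F(\rho):=\nu_\rho(R_0),
\]
where $\nu_\rho$ is the Bernoulli product measure of density $\rho$. In the diffusive scaling $\lambda=N^2$, the particle density converges to the solution of $\partial_t\rho=\Delta\rho+F(\rho)$. The regime in which $\lambda$ is large but fixed and the volume is infinite was studied by Durrett and Neuhauser \cite{dn}. The function $F$ is a polynomial with $F(0)>0>F(1)$. Our only hypothesis on the rates is the following.

\begin{assumptionH} (High temperature)
The function $F$ has exactly one zero $\rho_*$ in $[0,1]$, and $\kappa:=-F'(\rho_*)>0$.
\end{assumptionH}

Equivalently, there are $\rho_*\in(0,1)$ and $c_*>0$ such that
\begin{equation}\label{onepoint}
F(\rho)(\rho-\rho_*)\le-c_*(\rho-\rho_*)^2\quad\text{for all }\rho\in[0,1].
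\end{equation}
This is weaker than the global dissipativity condition $\max F'<0$, and it does not require the interaction to be small.

We ask whether the stability of the macroscopic equation is inherited by the particle system in two strong senses. For $f:\Omega\to\mathbb{R}$, let $\partial_xf(\eta):=(1-2\eta_x)(f(\eta^x)-f(\eta))$ be the increment of $f$ when $\eta_x$ goes from $0$ to $1$, and let $|\partial f|^2:=\sum_x(\partial_xf)^2$. A probability measure $\nu$ satisfies the \emph{Poincar\'e inequality} with constant $C$ if
\begin{equation}\label{poincare}
\Var_\nu(f)\le C\,\nu\big(|\partial f|^2\big)\quad\text{for all }f .
\end{equation}
The first question is whether $\mu$ satisfies \eqref{poincare} uniformly in $N$ and $\lambda$. For the second, define the mixing times
\[
t_\eta(\varepsilon):=\inf\{t\ge0:\|\delta_\eta P_t-\mu\|_{TV}\le\varepsilon\},\qquad t_{\rm mix}(\varepsilon):=\max_\eta t_\eta(\varepsilon).
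\]
One speaks of \emph{cutoff} if $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1-\varepsilon)\to1$ for each $\varepsilon\in(0,1)$. The second question is whether Assumption H implies mixing in time $O(\log N)$, with cutoff.

The known results on mixing, all for $\lambda=N^2$, are as follows. In dimension one, Tsunoda \cite{tsunoda} showed that the mixing time is exponentially large if the potential $-\int F$ has more than one local minimum. Also in dimension one, Tanaka and Tsunoda \cite{tt} proved the bound $O(\log N)$ when the potential is strictly convex and the rates are \emph{attractive}, that is, when the dynamics preserves the natural order on $\Omega$. The closest result to ours is due to Tran \cite{tran}. For attractive rates in the whole high temperature regime, he proved cutoff in dimensions one and two, obtained pre-cutoff in every dimension, and identified the spectral gap. This left open the existence of cutoff for $d\ge3$, and the whole question for rates that are not attractive.

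Concerning the steady state, its hydrostatic limit and large deviations in dimension one were obtained in \cite{lt} and \cite{flt}. Gon\c{c}alves, Jara, Marinho and Menezes \cite{gjmm} proved a central limit theorem for a weakly interacting model in dimensions $d\le3$. The recent work on critical fluctuations \cite{dl,clt} uses logarithmic Sobolev inequalities for explicit reference measures, not for $\mu$ itself. The curvature criterion of Caputo, M\"unch and Salez \cite{cms} gives entropy decay for stirring with independent flips, where $\mu$ is a product measure, but for a general non-reversible chain it needs information on the time reversal. We know of no uniform Poincar\'e inequality for $\mu$ outside a perturbative regime.

We answer both questions in every dimension under Assumption H alone. The difficulty without attractiveness is a loss of cancellations. We have $F'(\rho)=\sum_y\nu_\rho(\partial_0R_y)$, whereas the basic coupling of two copies of the process creates discrepancies at the rates $|\partial_0R_y|$, $y\ne0$. So that coupling need not contract even if $F'<0$ everywhere.

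We therefore follow one discrepancy along the stirring and keep the signs of its effects. This leads to a Feynman--Kac formula for $\partial_xP_tf$ with a remainder which involves second derivatives at nearby sites. The remainder is small because the flips control the $\ell^2$ norm of \emph{all} second derivatives, while two stirred labels are rarely close to each other. The Feynman--Kac weight can be exponentially large on some paths, but only its second moment is needed. That moment is governed by the hydrodynamic equation, from any initial state. The Poincar\'e inequality then follows from the martingale representation of $f(X_t)$.

Several ingredients come from earlier work. The passage from gradient estimates to local Poincar\'e inequalities is the semigroup method of Bakry and \'Emery, see \cite{bgl}. For jump SDEs, Wu \cite{wu} derived functional inequalities from bounds on the integrands in the martingale representation. Majka \cite{majka} removed global dissipativity from that argument by estimating these conditional expectations directly, allowing a constant prefactor. Our comparison of stirred and independent particles follows \cite{liggett} and \cite{fpsv}. The principle that Poincar\'e inequalities for the laws $\delta_\eta P_t$ control the cutoff window is due to Salez \cite{salez} and to Pedrotti and Salez \cite{ps}.

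\section{Main results}

All our results hold as soon as
\[
\ell:=\min\{N,\sqrt\lambda\}
\]
is large enough. No relation between $N$ and $\lambda$ is needed, so both scalings mentioned in the introduction are covered. In Theorems \ref{thmGradient}--\ref{thmCutoff} the constants depend only on $d$, on the function $c$, and on the exponents $\gamma,\gamma'$ where these appear. Everything rests on the following estimate.

\begin{theorem}\label{thmGradient}
Suppose that Assumption H holds and let $0<\gamma<\kappa$. There exist $C$ and $\ell_0$ such that, if $\ell\ge\ell_0$, then for all $f:\Omega\to\mathbb{R}$ and $t\ge0$,
\begin{equation}\label{gradient}
|\partial P_tf|^2\le Ce^{-2\gamma t}\,P_t\big(|\partial f|^2\big)\quad\text{pointwise on }\Omega.
\end{equation}
\end{theorem}

Its first consequence concerns the steady state and the laws of the process at finite times.

\begin{theorem}\label{thmPoincare}
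Suppose that Assumption H holds. There exist $C_P$ and $\ell_0$ such that, if $\ell\ge\ell_0$, then the inequality \eqref{poincare} holds with constant $C_P$ for $\mu$. It also holds with constant $C_P$ for $\nu P_t$, where $t\ge0$ and $\nu$ is any product measure, possibly a point mass. Moreover, if $0<\gamma<\kappa$ and $\ell$ is large enough, then
\begin{equation}\label{L2decay}
\Var_\mu(P_tf)\le Ce^{-2\gamma t}\Var_\mu(f)\quad\text{for all }f\text{ and }t\ge0.
\end{equation}
\end{theorem}

The Dirichlet form of the process satisfies $-\mu(fLf)\ge\frac a2\mu(|\partial f|^2)$. Hence Theorem \ref{thmPoincare} implies the Poincar\'e inequality for that form, and shows that its stirring part is not needed.

Let $\gap(L)$ be the minimum of $-\operatorname{Re}z$ over the non-zero eigenvalues $z$ of $L$.

\begin{theorem}\label{thmCutoff}
Suppose that Assumption H holds and let $0<\gamma<\kappa<\gamma'$. There exist $C$ and $\ell_0$ such that the following statements hold for $\ell\ge\ell_0$.
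\begin{enumerate}
\item We have $\gamma\le\gap(L)\le\gamma'$, and for all $t\ge0$,
\begin{equation}\label{TVbounds}
1-Cn^{-1}e^{2\gamma't}\le\max_\eta\|\delta_\eta P_t-\mu\|_{TV}\le C\sqrt n\,e^{-\gamma t}.
\end{equation}
\item For all $\eta\in\Omega$ and $\varepsilon\in(0,1/2)$,
\begin{equation}\label{window}
t_\eta(\varepsilon)-t_\eta(1-\varepsilon)\le C\log(1/\varepsilon).
\end{equation}
\end{enumerate}
In particular, as $\ell\to\infty$, the gap converges to $\kappa$ and there is cutoff with a bounded window at
\[
t_{\rm mix}(\varepsilon)=(1+o(1))\,\frac{d}{2\kappa}\log N .
\]
\end{theorem}

Since the estimates are uniform in the volume, they pass to the infinite system.

\begin{corollary}\label{corInfinite}
Suppose that Assumption H holds and let $0<\gamma<\kappa$. For every sufficiently large $\lambda$, the process \eqref{generator} on $\{0,1\}^{\Z^d}$ has a unique invariant measure $\mu$. For every local function $f$ we have $\Var_\mu(f)\le C_P\,\mu(|\partial f|^2)$ and
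\[
\sup_\eta|P_tf(\eta)-\mu(f)|\le C_{f,\lambda}\,e^{-\gamma t}\quad\text{for all }t\ge0.
\]
\end{corollary}

\begin{example}
Let $\bar\eta$ be the average of $\eta$ over the $2d$ neighbours of the origin, and take
\[
c(\eta)=(1-\eta_0)(k_0+k_1\bar\eta)+\eta_0(1+k_2\bar\eta),\qquad k_0>0,\quad k_1,k_2\ge0 .
\]
This describes immigration, reproduction and death with competition. The function $F(\rho)=(1-\rho)(k_0+k_1\rho)-\rho(1+k_2\rho)$ is concave, so Assumption H holds for all values of the parameters. The rates are not attractive if $k_2>0$, and global dissipativity fails if $k_1>k_0+1$.
\end{example}

\begin{remark}\label{remSharp}
Assumption H is necessary for Theorem \ref{thmGradient}: it holds whenever \eqref{gradient} holds with fixed $C,\gamma>0$ along some sequence with $\ell\to\infty$. We check this at the end of Section \ref{secPoincare}. On the other hand, we do not obtain an explicit value of $\ell_0$, and we do not prove a logarithmic Sobolev inequality for $\mu$.
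\end{remark}

In Section \ref{secDerivatives} we derive energy estimates for derivatives transported by the stirring, and we bound the remainder in the Feynman--Kac formula. Section \ref{secEquilibrium} identifies the weight in that formula. Theorems \ref{thmGradient} and \ref{thmPoincare} are proved in Section \ref{secPoincare}, and Theorem \ref{thmCutoff} and Corollary \ref{corInfinite} in Section \ref{secCutoff}.

Throughout the proofs, constants $C$ do not depend on $N$, $\lambda$, the initial state or the test function. Dependence on a time horizon $T$ is indicated by writing $C_T$. The symbol $o(1)$ denotes a quantity tending to zero as $\ell\to\infty$ while the auxiliary parameters, such as $T$ and $\tau$, are fixed. The convergence is uniform in the initial state, the sites and the test function.

\section{Bounds on derivatives along the stirring}\label{secDerivatives}

Assumption H is not used in this section. We construct the process as follows. Initially each site $x$ carries the label $x$. Each edge has a Poisson clock of rate $\lambda$. When it rings, the labels at its endpoints are exchanged together with their spins. Each label has a Poisson clock of rate $b$. When it rings while the label is at $z$, the spin at $z$ flips with probability $c_z/b$. All clocks are independent.

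Let $Z_s(x)$ be the position of the label $x$ at time $s$. Then $Z_s$ is a random permutation of $\T$ which depends only on the edge clocks. We write $(\cF_s)_{s\ge0}$ for the filtration of the construction, and $\E=\E_\eta$ for the expectation when $X_0=\eta$.

\subsection{Energy estimates}
For $A\subset\T$ put $\partial_A=\prod_{x\in A}\partial_x$, and let $|\partial^kf|^2=\sum_{|A|=k}(\partial_Af)^2$. Note that $\partial_x\partial_x=0$. The flip part of $L$ is $\sum_yR_y\partial_y$. Let $A^{xy}$ be the image of $A$ under the transposition of $x$ and $y$. The pair $(Z_s(A),X_s)$ is a Markov process with generator
\[
\widehat L\Phi(A,\eta)=\lambda\sum_{x\sim y}\big(\Phi(A^{xy},\eta^{xy})-\Phi(A,\eta)\big)+\sum_yR_y\,\partial_y\Phi(A,\eta).
\]
Applying $\partial_A$ to $\eta\mapsto f(\eta^{xy})$ gives $(\partial_{A^{xy}}f)(\eta^{xy})$. Hence, for $\Phi(A,\eta)=\partial_Af(\eta)$,
\begin{equation}\label{commutation}
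\partial_ALf=\widehat L\Phi(A,\cdot)+K_Af,\qquad K_Af:=\sum_y\big(\partial_A(R_y\partial_yf)-R_y\partial_A\partial_yf\big).
\end{equation}
The operator $K_A$ does not involve $\lambda$. The discrete Leibniz rule reads
\[
\partial_A(gh)=\sum_{A'\cup A''=A}\ \prod_{x\in A'\cap A''}(1-2\eta_x)\ \partial_{A'}g\ \partial_{A''}h .
\]
So $K_Af$ is a sum of terms $\pm\partial_{A'}R_y\,\partial_{A''\cup\{y\}}f$ with $A'\cup A''=A$, $\emptyset\ne A'\subset y+B$ and $y\notin A''$. For $|A|\le2$ there are boundedly many such terms, and each derivative of $f$ occurs for boundedly many $A$. Therefore
\begin{equation}\label{Kbound}
\sum_{|A|=k}(K_Af)^2\le C\sum_{j=1}^{k+1}|\partial^jf|^2,\qquad k=1,2.
\end{equation}

Define
\[
\Gamma_Af(\eta):=\lambda\sum_{x\sim y}\big(\partial_{A^{xy}}f(\eta^{xy})-\partial_Af(\eta)\big)^2+\sum_yc_y(\eta)\big(\partial_y\partial_Af(\eta)\big)^2
\]
and $\Gamma^kf:=\sum_{|A|=k}\Gamma_Af$. In particular $\Gamma^0f=L(f^2)-2fLf$.

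For an edge $\{x,y\}$, let $\nabla_{xy}f(\eta)$ be the value of $f$ when $(\eta_x,\eta_y)$ is set to $(1,0)$, minus its value when this pair is set to $(0,1)$. Checking the two values of $\eta_y$, we find
\begin{equation}\label{exchange}
\partial_xf(\eta)-\partial_yf(\eta^{xy})=\nabla_{xy}f(\eta),\qquad
\partial_yf(\eta^{xy})-\partial_yf(\eta)=(\eta_y-\eta_x)\,\partial_x\partial_yf(\eta).
\end{equation}
Since also $|f(\eta^{xy})-f(\eta)|\le|\nabla_{xy}f(\eta)|$, we get
\begin{equation}\label{Gammabounds}
\Gamma^kf\ge a|\partial^{k+1}f|^2,\qquad\Gamma^1f\ge\lambda\sum_{x\sim y}(\nabla_{xy}f)^2,\qquad\Gamma^0f\le\Gamma^1f+b|\partial f|^2 .
\end{equation}

Now fix $\eta$, $f$ and a horizon $T>0$. For $0\le s\le T$ set $f_s=P_{T-s}f$ and
\[
G^A_s:=\partial_{Z_s(A)}f_s(X_s),\qquad E_k(s):=\E\,|\partial^kf_s|^2(X_s),\qquad I_k(s):=\E\,\Gamma^kf_s(X_s).
\]
As $Z_s$ is a permutation, $E_k(s)=\sum_{|A|=k}\E(G_s^A)^2$. Observe that
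\[
E_1(0)=|\partial P_Tf|^2(\eta),\qquad E_1(T)=P_T(|\partial f|^2)(\eta).
\]
By \eqref{commutation} and Dynkin's formula, the process
\begin{equation}\label{martingale}
G_s^A+\int_0^sK_{Z_u(A)}f_u(X_u)\,du
\end{equation}
is a martingale with predictable quadratic variation $\int_0^s\Gamma_{Z_u(A)}f_u(X_u)\,du$. For $A=\emptyset$ this gives
\begin{equation}\label{varianceIdentity}
\Var_{\delta_\eta P_T}(f)=\int_0^TI_0(s)\,ds .
\end{equation}

\begin{lemma}\label{lemEnergy}
For $k=1,2$ we have
\begin{equation}\label{diffIneq}
E_k'\ge\tfrac12I_k-C(E_1+\dots+E_k).
\end{equation}
Consequently, for $0\le s\le T$ and $0<h\le T$,
\begin{gather}
E_1(s)+\frac12\int_s^TI_1\le e^{C(T-s)}E_1(T),\label{energy1}\\
\int_0^T(E_1+E_2)\le C_TE_1(T),\qquad\int_0^{T-h}(I_2+E_3)\le\frac{C_T}{h}E_1(T).\label{energy2}
\end{gather}
Moreover,
\begin{equation}\label{finiteTime}
\Var_{\delta_\eta P_t}(f)\le C_TP_t(|\partial f|^2)(\eta)\ \text{ for }t\le T,\qquad|\partial P_1f|^2(\eta)\le C\Var_{\delta_\eta P_1}(f).
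\end{equation}
\end{lemma}

\begin{proof}
By \eqref{martingale}, \eqref{Kbound} and the Cauchy--Schwarz inequality,
\[
E_k'\ge I_k-CE_k^{1/2}(E_1+\dots+E_{k+1})^{1/2}\ge I_k-\tfrac a2E_{k+1}-C(E_1+\dots+E_k).
\]
Since $aE_{k+1}\le I_k$, this proves \eqref{diffIneq}. Gronwall's lemma gives \eqref{energy1}, and the first bound in \eqref{energy2} follows because $aE_2\le I_1$.

That bound provides a time $s_1\in[T-h,T]$ with $(E_1+E_2)(s_1)\le C_Th^{-1}E_1(T)$. We apply Gronwall's lemma on $[0,s_1]$ to the inequality $(E_1+E_2)'\ge\frac12I_2-C(E_1+E_2)$. Together with $aE_3\le I_2$, this yields the second bound in \eqref{energy2}.

Finally, $aE_1\le I_0\le I_1+bE_1$ by \eqref{Gammabounds}. Thus the first bound in \eqref{finiteTime} follows from \eqref{varianceIdentity} and \eqref{energy1} with horizon $t$. For the second, take $T=1$ and note that $E_1(0)\le e^{C}E_1(s)$ for all $s\le1$, by \eqref{diffIneq}.
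\end{proof}

\subsection{The remainder}
Let $p_t$ be the transition function of the random walk on $\T$ which crosses each edge at rate one. We use two standard bounds. For $x\sim x'$ and some $c_0>0$,
\begin{equation}\label{heatKernel}
\begin{gathered}
\max_{x,y}p_t(x,y)\le C\min\{N,\sqrt{1+t}\}^{-d}\le C\pi(t),\qquad\sum_y|p_t(x,y)-p_t(x',y)|\le C\omega(t),\\
\text{where}\quad\pi(t):=(1+t)^{-1/2}+N^{-1},\qquad\omega(t):=(1+t)^{-1/2}e^{-c_0t/N^2}.
\end{gathered}
\end{equation}
We also need Liggett's comparison inequality \cite[Proposition VIII.1.7]{liggett}, in the following special case. For $x\ne y$ and $D\subset\T$,
\[
\PP\big(Z_s(x)\in D,\ Z_s(y)\in D\big)\le p_{\lambda s}(x,D)\,p_{\lambda s}(y,D).
\]
Call a pair $\{x,y\}$ of distinct sites \emph{close} if $y\in x+B$. Summing the last inequality over all translates $D$ of $B$, we obtain
\begin{equation}\label{close}
\PP\big(Z_s(A)\text{ is close}\big)\le C\pi(\lambda s)\quad\text{whenever }|A|=2 .
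\end{equation}

For a single site, the Leibniz rule gives
\[
K_{\{x\}}f=\sum_{y\in x+B}\partial_xR_y\,\big(\partial_yf+(1-2\eta_x)\partial_x\partial_yf\big).
\]
We split this into a potential term and a remainder:
\begin{equation}\label{split}
K_{\{x\}}f=v_x\,\partial_xf+Q_xf,\qquad v_x:=\sum_y\partial_xR_y .
\end{equation}
The function $v_x$ is bounded and depends only on the spins within distance $2r$ of $x$.

\begin{lemma}\label{lemRemainder}
For every fixed $T>0$,
\[
\int_0^T\Big(\E\sum_x(Q_xf_s)^2(X_s)\Big)^{1/2}ds\le o(1)\,E_1(T)^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{exchange}, $|\partial_xf-\partial_yf|\le|\nabla_{xy}f|+|\partial_x\partial_yf|$ for $x\sim y$. Joining $x$ to each $y\in x+B$ by a shortest path, we deduce that
\[
\sum_x(Q_xf)^2\le C\sum_{x\sim y}(\nabla_{xy}f)^2+C\sum_{A\text{ close}}(\partial_Af)^2 .
\]
By \eqref{Gammabounds} and \eqref{energy1}, the first sum contributes at most $C_T\lambda^{-1/2}E_1(T)^{1/2}$ to the integral in the statement. It remains to bound $\int_0^Tq(s)^{1/2}ds$, where
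\[
q(s):=\sum_{|A|=2}\E\big[\mathbf 1_{\{Z_s(A)\text{ is close}\}}(G_s^A)^2\big]\le E_2(s).
\]

Fix $0<h<\min\{1,T/2\}$ and put $\tau=h^2$. By the Cauchy--Schwarz inequality and \eqref{energy2}, the intervals $[0,h]$ and $[T-h,T]$ contribute at most $C_Th^{1/2}E_1(T)^{1/2}$.

For $s\in[h,T-h]$ we compare $G_s^A$ with $G^A_{s-\tau}$, which is $\cF_{s-\tau}$-measurable. The Markov property and \eqref{close} give
\[
q(s)\le C\pi(\lambda\tau)E_2(s-\tau)+2\sum_{|A|=2}\E\big(G_s^A-G_{s-\tau}^A\big)^2 .
\]
By \eqref{martingale} and \eqref{Kbound}, the last sum is at most $C\int_{s-\tau}^s(I_2+E_1+E_2+E_3)$. Integrating in $s$ and using \eqref{energy2}, we get
\[
\int_h^{T-h}q(s)\,ds\le C_T\big(\pi(\lambda\tau)+\tau/h\big)E_1(T).
\]
Altogether,
\[
\int_0^Tq(s)^{1/2}ds\le C_T\big(h+\pi(\lambda h^2)\big)^{1/2}E_1(T)^{1/2}.
\]
Now let $\ell\to\infty$ and then $h\to0$.
\end{proof}

\section{Local equilibrium seen from a label}\label{secEquilibrium}

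In this section we show that the time average of
\[
V_s^x:=v_{Z_s(x)}(X_s)
\]
is eventually close to $-\kappa$, from any initial configuration.

\subsection{Pure stirring}
Let $S_t$ be the semigroup of stirring at rate one, without flips. Set
\[
\epsilon(t):=\frac{\log(2+t)}{\sqrt{1+t}}+\frac{\log N}{N}.
\]
Elementary integration shows that $\pi(t)+\omega(t)+\int_0^t\omega(s)^2\pi(t-s)\,ds\le C\epsilon(t)$.

\begin{lemma}\label{lemStirring}
Let $u_t(y)=\sum_zp_t(y,z)\eta_z$. For all $\eta$, $x$, $y$ and $t\ge0$,
\begin{gather}
\big|S_tR_y(\eta)-F(u_t(y))\big|\le C\epsilon(t),\label{LE0}\\
\Big|\sum_y\partial_xS_tR_y(\eta)-\sum_yp_t(x,y)F'(u_t(y))\Big|\le C\epsilon(t).\label{LE1}
\end{gather}
\end{lemma}

\begin{proof}
The function $R_0$ is a linear combination of monomials $\eta_A=\prod_{z\in A}\eta_z$ with $A\subset B$, and $F(\rho)$ is the same combination of the powers $\rho^{|A|}$. So it suffices to prove the bounds with $R_y$ replaced by $\eta_{y+A}$ and $F(\rho)$ by $\rho^k$, where $k=|A|\ge1$.

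Let $A_t$ be the image of $A$ under stirring at rate one. By self-duality, $S_t\eta_A=\E\,\eta_{A_t}$. Put $\Pi_s(A)=\prod_{z\in A}u_s(z)$. Subtracting from $\frac{d}{ds}\Pi_s(A)$ the generator of $(A_t)$ applied to $\Pi_s$ leaves
\[
J_s(A):=\sum_{\{z,z'\}\subset A,\ z\sim z'}\big(u_s(z)-u_s(z')\big)^2\,\Pi_s(A\setminus\{z,z'\}).
\]
By Duhamel's formula and translation invariance,
\begin{equation}\label{duhamel}
S_t\eta_{y+A}=\Pi_t(y+A)-\int_0^t\E\,J_s(y+A_{t-s})\,ds .
\end{equation}
The function $J_s$ vanishes on sets containing no edge. By \eqref{close}, the set $A_{t-s}$ contains an edge with probability at most $C\pi(t-s)$. By \eqref{heatKernel}, we have $|J_s|\le C\omega(s)^2$ and $|\Pi_t(y+A)-u_t(y)^k|\le C\omega(t)$. This proves \eqref{LE0}.

For \eqref{LE1}, apply $\partial_x$ to \eqref{duhamel} and sum over $y$. We have $\partial_xu_s(z)=p_s(x,z)$, and we change the factors of each product one at a time. In $J_s(y+A')$, the change in a difference of two neighbouring values of $u_s$ has absolute sum over $y$ at most $C\omega(s)$. It is multiplied by the other difference, which is at most $C\omega(s)$. The change in any remaining factor has sum $1$ over $y$, and it is multiplied by both differences. Hence
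\[
\sum_y|\partial_xJ_s(y+A')|\le C\omega(s)^2\quad\text{for every set }A'\text{ of size }k,
\]
and the integral in \eqref{duhamel} again contributes at most $C\epsilon(t)$.

In $\Pi_t(y+A)$, all factors differ from one another by at most $C\pi(t)$, whether they are evaluated at $\eta$ or at $\eta^x$. Therefore
\[
\sum_y\partial_x\Pi_t(y+A)=\sum_y\sum_{z\in A}p_t(x,y+z)\big(u_t(y+z)^{k-1}+O(\pi(t))\big).
\]
The right hand side equals $\sum_yp_t(x,y)\,k\,u_t(y)^{k-1}+O(\pi(t))$, as required.
\end{proof}

\subsection{Stirring with flips}
Fix $T>0$ and $\tau\in(0,1)$. Let $m_s(y)=\E X_s(y)$, and for $s\in[\tau,T]$ let
\[
U_s(y):=\sum_zp_{\lambda\tau}(y,z)X_{s-\tau}(z)\in[0,1].
\]
By \eqref{finiteTime} and \eqref{heatKernel},
\begin{equation}\label{varU}
\Var\big(U_s(y)\big)\le C_T\sum_zp_{\lambda\tau}(y,z)^2=o(1).
\end{equation}

We will repeatedly neglect the flips during $[s-\tau,s]$, for the following reason. Suppose that boundedly many labels are selected using only the edge clocks. Then, conditionally on $\cF_{s-\tau}$, the probability that the clock of one of them rings during $[s-\tau,s]$ is at most $C\tau$. This applies to the labels which at time $s$ lie near a given site, or near $Z_s(x)$. For instance,
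\begin{equation}\label{meanU}
|\E U_s(y)-m_s(y)|\le C\tau .
\end{equation}

Let $\rho^0$ and $\rho^1$ be the solutions of $\dot\rho=F(\rho)$ started from $0$ and $1$. The next lemma does not need Assumption H.

\begin{lemma}\label{lemMean}
For fixed $T$, uniformly in $s\le T$,
\[
\rho^0(s)-o(1)\le m_s(y)\le\rho^1(s)+o(1).
\]
If the initial configuration is identically equal to $i\in\{0,1\}$, then $m_s(y)=\rho^i(s)+o(1)$.
\end{lemma}

\begin{proof}
We have $\frac{d}{ds}m_s(y)=\lambda\Delta m_s(y)+\E R_y(X_s)$, where $\Delta$ is the discrete Laplacian. Let $s\ge\tau$. Neglecting flips, and then using \eqref{LE0}, \eqref{varU} and \eqref{meanU}, we obtain
\[
\E R_y(X_s)=\E F(U_s(y))+O(\tau)+o(1)=F(m_s(y))+O(\tau)+o(1).
\]
The quantity $\delta(s):=\max_y|\E R_y(X_s)-F(m_s(y))|$ is bounded and $\tau$ is arbitrary, so $\int_0^T\delta(s)\,ds=o(1)$.

The Laplacian is non-positive at a maximum. Hence $\overline m_s:=\max_ym_s(y)$ satisfies $\overline m_s'\le F(\overline m_s)+\delta(s)$ for almost every $s$, and Gronwall's lemma gives $\overline m_s\le\rho^1(s)+o(1)$. The minimum is treated in the same way. For a constant initial configuration, $m_s$ is constant in space and $|m_s'-F(m_s)|\le\delta(s)$, which gives the last claim.
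\end{proof}

\begin{lemma}\label{lemPotential}
Suppose that Assumption H holds, and let $C_*=1+c_*^{-1}\max_{[0,1]}|F''|$. For fixed $0\le t\le T$,
\[
\PP\Big(\Big|\int_t^T(V_s^x+\kappa)\,ds\Big|>C_*e^{-c_*t}\Big)=o(1).
\]
\end{lemma}

\begin{proof}
For $s\ge\tau$ put $\overline V_s=\E[V_s^x\,|\,\cF_{s-\tau}]$. The variables $V_s^x-\overline V_s$ are bounded, and two of them are orthogonal if their times differ by more than $\tau$. Thus their integral over any subinterval of $[\tau,T]$ has $L^2$ norm at most $C_T\sqrt\tau$.

Recall that $v_z=\partial_z\sum_yR_y$. In the absence of flips, the term $K_A$ in \eqref{commutation} vanishes. So, for pure stirring started from $\zeta$, the expectation of $v_{Z_\tau(z)}(X_\tau)$ equals $\sum_y\partial_zS_{\lambda\tau}R_y(\zeta)$. Neglecting flips and applying \eqref{LE1}, we get
\[
\overline V_s=\sum_yp_{\lambda\tau}\big(Z_{s-\tau}(x),y\big)F'(U_s(y))+O(\tau)+o(1).
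\]
By \eqref{onepoint}, $|\rho^i(s)-\rho_*|\le e^{-c_*s}$ for $i=0,1$. Lemma \ref{lemMean} and \eqref{meanU} therefore imply
\[
|\overline V_s+\kappa|\le\max|F''|\,\big(e^{-c_*s}+Y_s\big)+C\tau+o(1),
\]
where
\[
Y_s:=\sum_yp_{\lambda\tau}\big(Z_{s-\tau}(x),y\big)\,\big|U_s(y)-\E U_s(y)\big| .
\]

We claim that $\E Y_s=o(1)$, uniformly in $s\in[\tau,T]$. Fix $k\ge1$. In expectation, the sites $y$ at sup-distance greater than $k\ell$ from $x$ contribute at most the probability that $Z_s(x)$ is such a site. There are no such sites if $\ell=N$. If $\ell=\sqrt\lambda$, the probability is at most $CT/k^2$ by Chebyshev's inequality. There are at most $C(k\ell)^d$ other sites, and $p_{\lambda\tau}\le C(\ell\sqrt\tau)^{-d}$. By \eqref{varU}, they contribute at most $Ck^d\tau^{-d/2}\,o(1)$. Letting $\ell\to\infty$ and then $k\to\infty$ proves the claim.

The times $s<\tau$ contribute at most $C\tau$ to the integral in the statement. Combining these estimates, we find
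\[
\E\Big(\Big|\int_t^T(V_s^x+\kappa)\,ds\Big|-(C_*-1)e^{-c_*t}\Big)_+\le C_T\sqrt\tau+o(1).
\]
Since $\tau$ is arbitrary, the left hand side is $o(1)$. Markov's inequality completes the proof.
\end{proof}

\section{Proofs of the gradient and Poincar\'e inequalities}\label{secPoincare}

Suppose that Assumption H holds. Define
\[
W_t^x:=\exp\int_0^t(V_s^x+\kappa)\,ds,\qquad\Lambda:=2e^{C_*},\qquad\widetilde W^x_T:=\min\{W_{T/2}^x,\Lambda\}.
\]
The variable $W_t^x$ is bounded by $e^{Ct}$. We apply Lemma \ref{lemPotential} on the intervals $[0,T]$, $[0,T/2]$ and $[T/2,T]$. It shows that for each fixed $T$, all sufficiently large $\ell$, and all $\eta$ and $x$,
\begin{equation}\label{weights}
\Lambda^{-1}\le\E_\eta W_T^x\le\big(\E_\eta(W_T^x)^2\big)^{1/2}\le\Lambda,\qquad
\big(\E_\eta(W_T^x-\widetilde W_T^x)^2\big)^{1/2}\le Ce^{-c_*T/2}.
\end{equation}
The constants $\Lambda$ and $C$ do not depend on $T$.

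\begin{lemma}\label{lemFK}
For fixed $T>0$ and every $f$,
\begin{equation}\label{FK}
\partial_xP_Tf(\eta)=e^{-\kappa T}\,\E_\eta\big[W_T^x\,\partial_{Z_T(x)}f(X_T)\big]+\mathcal R_x(\eta),
\end{equation}
where $\sum_x\mathcal R_x^2\le o(1)\,P_T(|\partial f|^2)$ pointwise.
\end{lemma}

\begin{proof}
By \eqref{martingale}, \eqref{split} and integration by parts, the process
\[
e^{-\kappa s}W_s^x\,G_s^{\{x\}}+\int_0^se^{-\kappa u}W_u^x\,Q_{Z_u(x)}f_u(X_u)\,du
\]
is a martingale. This gives \eqref{FK}, with $\mathcal R_x$ equal to the expectation of the integral at $s=T$. The weights are at most $C_T$ and $Z_u$ is a permutation. So the inequalities of Minkowski and Jensen bound $(\sum_x\mathcal R_x^2)^{1/2}$ by $C_T$ times the integral in Lemma \ref{lemRemainder}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmGradient}]
We use the Cauchy--Schwarz inequality for each label separately. By \eqref{weights},
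\[
\sum_x\Big(\E_\eta\big[W_T^x\,\partial_{Z_T(x)}f(X_T)\big]\Big)^2\le\Lambda^2\,\E_\eta\sum_x\big(\partial_{Z_T(x)}f(X_T)\big)^2=\Lambda^2P_T(|\partial f|^2)(\eta).
\]
Lemma \ref{lemFK} now gives
\[
|\partial P_Tf|\le\big(\Lambda e^{-\kappa T}+o(1)\big)\big(P_T(|\partial f|^2)\big)^{1/2}.
\]
Choose $T$ so that $2\Lambda e^{-\kappa T}\le e^{-\gamma T}$. For large $\ell$ we then have $|\partial P_Tf|^2\le e^{-2\gamma T}P_T(|\partial f|^2)$ for all $f$. Since $P_T$ preserves pointwise inequalities, this bound can be iterated. The remaining time $s<T$ is handled by the estimate $|\partial P_sf|^2\le e^{Cs}P_s(|\partial f|^2)$, which is contained in \eqref{energy1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmPoincare}]
We use the notation of Section \ref{secDerivatives} with an arbitrary horizon $t$. Theorem \ref{thmGradient} with $\gamma=\kappa/2$ gives
\[
E_1(s)=P_s\big(|\partial P_{t-s}f|^2\big)(\eta)\le Ce^{-\kappa(t-s)}E_1(t).
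\]
Hence $\int_0^tE_1\le CE_1(t)$. Integrating \eqref{diffIneq}, we also get $\int_0^tI_1\le CE_1(t)$. Neither constant depends on $t$. By \eqref{varianceIdentity} and \eqref{Gammabounds},
\[
\Var_{\delta_\eta P_t}(f)\le\int_0^t(I_1+bE_1)\le CP_t(|\partial f|^2)(\eta).
\]
Letting $t\to\infty$ proves the inequality for $\mu$.

A product measure $\nu$ satisfies \eqref{poincare} with constant $1/4$, by the Efron--Stein inequality. Using Theorem \ref{thmGradient} again, we obtain
\[
\Var_{\nu P_t}(f)=\int\Var_{\delta_\eta P_t}(f)\,\nu(d\eta)+\Var_\nu(P_tf)\le C\,\nu P_t(|\partial f|^2).
\]

Finally, let $t\ge1$. The Poincar\'e inequality for $\mu$, Theorem \ref{thmGradient} and the second bound in \eqref{finiteTime} give
\[
\Var_\mu(P_tf)\le Ce^{-2\gamma(t-1)}\mu\big(|\partial P_1f|^2\big)\le Ce^{-2\gamma t}\Var_\mu(f).
\]
For $t\le1$, the bound \eqref{L2decay} holds because $P_t$ is a contraction in $L^2(\mu)$.
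\end{proof}

We record a simple fact for later use. For any $g:\Omega\to\mathbb{R}$ and $\eta,\zeta\in\Omega$,
\begin{equation}\label{osc}
|g(\zeta)-g(\eta)|\le\sqrt n\,\max|\partial g| .
\end{equation}
Indeed, let $\sigma_\theta$ be the product measure with means $(1-\theta)\eta_x+\theta\zeta_x$. Then $\frac{d}{d\theta}\sigma_\theta(g)=\sum_x(\zeta_x-\eta_x)\sigma_\theta(\partial_xg)$, and \eqref{osc} follows from the Cauchy--Schwarz inequality.

From now on, $M(\eta)=\sum_x\eta_x$, and $\mathbf 0$ and $\mathbf 1$ are the constant configurations.

\begin{proof}[Proof of the claim in Remark \ref{remSharp}]
Here we assume \eqref{gradient} instead of Assumption H. Since $|\partial M|^2=n$, the bound \eqref{osc} gives $P_tM(\mathbf 1)-P_tM(\mathbf 0)\le Cne^{-\gamma t}$. By Lemma \ref{lemMean}, $\rho^1(t)-\rho^0(t)\le Ce^{-\gamma t}$ for all $t$. Every zero of $F$ in $[0,1]$ lies between $\rho^0(t)$ and $\rho^1(t)$. So there is only one, say $\rho_*$, and $F'(\rho_*)\le0$. If $F'(\rho_*)=0$, then $|F(\rho)|\le C(\rho-\rho_*)^2$, and $\rho^1(t)-\rho_*$ cannot decay faster than a multiple of $1/t$. Hence $F'(\rho_*)<0$.
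\end{proof}

\section{Proofs of the mixing estimates}\label{secCutoff}

For the lower bounds we must show that the mean density relaxes at a rate not much larger than $\kappa$, at arbitrarily large times. Without attractiveness, the derivatives of $P_tM$ have no obvious sign. We show that they stay in a cone around the positive constants.

\begin{lemma}\label{lemLower}
Suppose that Assumption H holds and let $\gamma'>\kappa$. There exists $T>0$ such that, for all sufficiently large $\ell$ and all integers $k\ge0$,
\[
P_{kT}M(\mathbf 1)-P_{kT}M(\mathbf 0)\ge n\,e^{-\gamma'kT}.
\]
\end{lemma}

\begin{proof}
Let $\xi_s=X_s(Z_s(0)+\cdot)$ be the configuration seen from the label $0$. This is a Markov process, and we denote its semigroup by $\widehat P_s$. If $\nu$ is translation invariant, then $\nu\widehat P_s=\nu P_s$. Indeed, the law of the configuration seen from the label $x$ then does not depend on $x$, and averaging over all labels is the same as averaging over all sites.

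Fix $\theta\in[0,1]$ and write $\sigma_s=\nu_\theta P_s$. Given a function $\varphi$, consider
\[
w(u)=\Var_{\sigma_{s+u}}(\widehat P_{t-u}\varphi),\qquad0\le u\le t.
\]
This is the variance of the martingale $\widehat P_{t-u}\varphi(\xi_{s+u})$ when $X_0$ has law $\nu_\theta$. Each spin of $\xi$ flips at rate at least $a$. By Theorem \ref{thmPoincare},
\[
w'(u)\ge a\,\sigma_{s+u}\big(|\partial\widehat P_{t-u}\varphi|^2\big)\ge c_1w(u),\qquad c_1:=a/C_P.
\]
Thus
\begin{equation}\label{envDecay}
\Var_{\sigma_s}(\widehat P_t\varphi)\le e^{-c_1t}\Var_{\sigma_{s+t}}(\varphi).
\end{equation}

Let $T$ be a number to be chosen below. For $0\le j\le k$ put
\[
\varphi_j=\partial_0P_{(k-j)T}M,\qquad\alpha_j=\sigma_{jT}(\varphi_j),\qquad\beta_j=\|\varphi_j\|_{L^2(\sigma_{jT})}.
\]
Then $\varphi_k=1$, so $\alpha_k=\beta_k=1$. For $j<k$, apply Lemma \ref{lemFK} to the translation invariant function $f=P_{(k-j-1)T}M$. It gives
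\[
\varphi_j(\eta)=e^{-\kappa T}\,\E_\eta\big[W_T^0\,\varphi_{j+1}(\xi_T)\big]+\mathcal R_0(\eta).
\]
The functions $\mathcal R_x$ are translates of $\mathcal R_0$, and the functions $\partial_xf$ are translates of $\varphi_{j+1}$. Integrating the bound on $\sum_x\mathcal R_x^2$ against $\sigma_{jT}$ and dividing by $n$, we get $\|\mathcal R_0\|_{L^2(\sigma_{jT})}\le o(1)\beta_{j+1}$.

Write $\varphi_{j+1}=\alpha_{j+1}+\psi$. Since $\widetilde W_T^0$ is $\cF_{T/2}$-measurable,
\[
\E_\eta\big[W_T^0\psi(\xi_T)\big]=\E_\eta\big[(W_T^0-\widetilde W_T^0)\psi(\xi_T)\big]+\E_\eta\big[\widetilde W_T^0\,\widehat P_{T/2}\psi(\xi_{T/2})\big].
\]
We estimate both terms in $L^2(\sigma_{jT})$. The first has norm at most $Ce^{-c_*T/2}\beta_{j+1}$, by \eqref{weights}. The second has norm at most $\Lambda e^{-c_1T/4}\beta_{j+1}$, by \eqref{envDecay} and because $\psi$ is centred under $\sigma_{(j+1)T}$.

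Now choose $T$ large, and then $\ell$ large, independently of $j$, $k$ and $\theta$. We can arrange that $2\Lambda\le e^{(\gamma'-\kappa)T}$ and
\begin{equation}\label{cone}
\big\|e^{\kappa T}\varphi_j-\alpha_{j+1}\overline W\big\|_{L^2(\sigma_{jT})}\le\frac{\beta_{j+1}}{8\Lambda^3},\qquad\text{where }\ \overline W(\eta):=\E_\eta W_T^0\in[\Lambda^{-1},\Lambda].
\end{equation}

Suppose that $\beta_{j+1}\le4\Lambda^2\alpha_{j+1}$. Then the right hand side of the inequality in \eqref{cone} is at most $\alpha_{j+1}/(2\Lambda)$, and so
\[
e^{\kappa T}\alpha_j\ge\frac{\alpha_{j+1}}{2\Lambda},\qquad e^{\kappa T}\beta_j\le2\Lambda\,\alpha_{j+1}.
\]
In particular $\beta_j\le4\Lambda^2\alpha_j$. By backward induction these bounds hold for every $j<k$, and hence
\[
\nu_\theta(\partial_0P_{kT}M)=\alpha_0\ge(2\Lambda e^{\kappa T})^{-k}\ge e^{-\gamma'kT}.
\]
It remains to integrate the identity $\frac{d}{d\theta}\nu_\theta(P_{kT}M)=n\,\nu_\theta(\partial_0P_{kT}M)$ over $\theta\in[0,1]$.
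\end{proof}

\begin{proof}[Proof of Theorem \ref{thmCutoff}]
The bound $\gap(L)\ge\gamma$ follows from \eqref{L2decay}. The function $t\mapsto P_tM(\mathbf 1)-P_tM(\mathbf 0)$ is a finite linear combination of terms $t^je^{zt}$, where $z$ is a non-zero eigenvalue of $L$. So Lemma \ref{lemLower} gives $\gap(L)\le\gamma'$.

Let $0\le f\le1$ and $t\ge1$. By \eqref{finiteTime} and Theorem \ref{thmGradient}, we have $|\partial P_tf|\le Ce^{-\gamma t}$. The upper bound in \eqref{TVbounds} now follows from \eqref{osc}. For $t\le1$ it is trivial once $C$ is large enough.

For the lower bound, let $t$ be a multiple of the time $T$ from Lemma \ref{lemLower}. For one of the two constant configurations $\eta$, we have
\[
|P_tM(\eta)-\mu(M)|\ge\tfrac12ne^{-\gamma't}.
\]
By Theorem \ref{thmPoincare}, the variance of $M$ is at most $C_Pn$ under both $\delta_\eta P_t$ and $\mu$. Chebyshev's inequality gives the lower bound in \eqref{TVbounds} for such $t$. The distance to $\mu$ is non-increasing in time, so the bound holds for all $t$ after a change of $C$.

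We turn to \eqref{window}. This step uses only Theorem \ref{thmPoincare}, and is a version of the principle from \cite{salez,ps}. We give a direct argument. Put
\[
\nu^t=\delta_\eta P_t,\qquad\bar\nu^t=\frac{\nu^t+\mu}{2},\qquad h_t=\frac{\nu^t-\mu}{\nu^t+\mu},\qquad\chi(t)=\bar\nu^t(h_t^2).
\]
The function $h_t$ is well defined because $\mu$ has full support. We have $|h_t|\le1$ and $\|\nu^t-\mu\|_{TV}=\bar\nu^t(|h_t|)$, so
\begin{equation}\label{LeCam}
\|\nu^t-\mu\|_{TV}^2\le\chi(t)\le\|\nu^t-\mu\|_{TV}.
\end{equation}
Both $\bar\nu^t$ and $h_t\bar\nu^t$ solve the forward Kolmogorov equation. Differentiating $\chi$, we therefore find
\[
\chi'(t)=\bar\nu^t\big(2h_tLh_t-L(h_t^2)\big)=-\bar\nu^t(\Gamma^0h_t)\le-\frac{a}{2C_P}\big(\Var_{\nu^t}(h_t)+\Var_\mu(h_t)\big).
\]
Moreover, $\nu^t(h_t)=\chi(t)$ and $\mu(h_t)=-\chi(t)$. Hence the sum of the two variances equals $2\chi(1-\chi)$, and
\[
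\chi'\le-c_1\chi(1-\chi),\qquad c_1=a/C_P.
\]
At time $t_\eta(1-\varepsilon)$ the ratio $\chi/(1-\chi)$ is at most $1/\varepsilon$, by \eqref{LeCam}. From then on it decays at least at the exponential rate $c_1$. After a further time $3c_1^{-1}\log(1/\varepsilon)$ we thus have $\chi\le\varepsilon^2$, and \eqref{LeCam} proves \eqref{window}.

Taking the maximum over $\eta$ gives the same bound for $t_{\rm mix}(\varepsilon)-t_{\rm mix}(1-\varepsilon)$. The final assertions follow because $\gamma$ and $\gamma'$ may be taken arbitrarily close to $\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corInfinite}]
Choose $\gamma_1\in(\gamma,\kappa)$. Let $\ell_0$ be large enough for Theorem \ref{thmPoincare} and for the upper bound in \eqref{TVbounds} with exponent $\gamma_1$. Fix $\lambda\ge\ell_0^2$ and a local function $f$.

We now attach the flip clocks to sites. Run the processes on $\Z^d$ and on $\T$ with the same clocks and the same initial spins in the box of side $N$ centred at the origin. The two values of $f(X_t)$ can differ only if the boundary of the box is joined to the support of $f$ by a time-ordered chain of rings, each within bounded distance of the previous one. For large $N$, the number of rings in such a chain is at least a fixed multiple of $N$. The expected number of chains of $k$ rings ending in the support of $f$ is at most $C_f(C\lambda t)^k/k!$.

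Take $N$ to be a sufficiently large multiple of $\lceil1+t\rceil$. Then the probability of a difference is at most $C_{f,\lambda}e^{-\kappa t}$. By \eqref{TVbounds}, the semigroup on $\Z^d$ satisfies
\[
\sup_{\eta,\zeta}|P_tf(\eta)-P_tf(\zeta)|\le C_{f,\lambda}(1+t)^{d/2}e^{-\gamma_1t}.
\]
An invariant measure exists by compactness. The last bound shows that it is unique and gives the stated convergence. Every local weak limit of the invariant measures on tori is invariant, and hence equals $\mu$. So the Poincar\'e inequality for local functions follows from Theorem \ref{thmPoincare} by letting $N\to\infty$.
\end{proof}

\end{document}
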